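\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\nr}{\operatorname{nrd}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
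\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{ThI}{Theorem I}
\newtheorem*{ThII}{Theorem II}

\begin{document}
\title{On Selmer groups of Rankin--Selberg convolutions at near central points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the rank part of the Bloch--Kato conjecture at the two near central points for a large class of Rankin--Selberg convolutions of Hilbert newforms of arbitrary weights, over totally real fields of odd degree. The main case is that of equal weights, where these points are \emph{non-critical}. Nothing is assumed about residual representations, ordinarity, or the non-vanishing of a Beilinson--Flach class.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The Bloch--Kato conjecture in weight zero}
Let $W$ be the $p$-adic realization of a pure motive of weight $0$ over a number field $F$. The conjectures of Bloch and Kato \cite{BK,FPR} predict that
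\begin{equation}\label{conj}
H^1_f(F,W)=0.
\end{equation}
If $W=\Hom(\rho,\rho')$, with $\rho$ and $\rho'$ pure of the same weight, this says that every geometric extension of $\rho$ by $\rho'$ splits. By global duality, (\ref{conj}) also determines the dimension of $H^1_f(F,W^*(1))$, the space on which the $p$-adic regulator is defined. It is therefore one of the standing hypotheses in Benois' theory of extra zeros at non-critical points \cite{Ben}. It appears as condition \textbf{C4)} in the work of Benois and Horte \cite{BH}, which is our starting point.

\subsection{Examples}
1) For Artin representations, (\ref{conj}) follows from the finiteness of class groups.

2) For adjoint representations of automorphic Galois representations, the first result is due to Flach \cite{Fl}. Very general theorems are now available through the Taylor--Wiles method; see \cite{NT,AHTW}, and \cite{CGH} for generic modular abelian surfaces.

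3) Suppose that $\rho$ and $\rho'$ come from elliptic newforms of \emph{different} weights. The relevant $L$-value is critical and non-zero. Under suitable hypotheses at $p$ and on the Galois image, (\ref{conj}) follows from the Euler system of Beilinson--Flach elements and its explicit reciprocity law \cite{LLZ,KLZ}.

4) Suppose that the two newforms have the \emph{same} weight. Then there are no critical values. The Euler system gives information only if the $p$-adic realization of the Beilinson--Flach element is non-zero. This would follow from the non-vanishing of a $p$-adic $L$-value outside the range of interpolation \cite{BDR,KLZ}, but neither fact is known in general. In part for this reason, the derivative formula of \cite{BH} is stated with substitutes for the regulator and the $\mathcal L$-invariant.

\subsection{The main result}
Let $F$ be a totally real field of odd degree; the case $F=\Q$ is allowed. Let $p$ be any prime. Consider two Hilbert newforms over $F$ of weights $(k_\tau)$ and $(k'_\tau)$, where the integers $k_\tau,k'_\tau\geqslant2$ all have the same parity. Let $\rho$ and $\rho'$ be their $p$-adic representations, Tate twisted so that they have the same motivic weight, and put
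\[
W=\Hom(\rho,\rho').
\]
We assume:
\begin{itemize}
\item[\textbf{H1)}] Neither form has complex multiplication, and $\rho'$ is not a twist of $\rho$ by a character.
\item[\textbf{H2)}] The character $\det\rho'/\det\rho$ has odd order.
\end{itemize}
Let $\Sigma$ be the set of finite places $v$ such that either both forms are in the discrete series at $v$, or $v\mid p$ and at least one of them is ramified at $v$. For $v\nmid p$ we set $H^1_e(F_v,W)=0$.

\begin{ThI}
The localization map
\[
H^1_f(F,W)\longrightarrow\bigoplus_{v\in\Sigma}H^1_f(F_v,W)/H^1_e(F_v,W)
\]
is injective. In particular, $H^1_f(F,W)=0$ if no Euler factor $L_v(W,s)$ with $v\in\Sigma$ has a pole at $s=0$.
\end{ThI}

At a common discrete series place, the Euler factor has such a pole only if the two local components are isomorphic. There is no condition at the places outside $\Sigma$, even if their Euler factors do have poles.

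\begin{corollary}\label{cor1}
1) If no $L_v(W,s)$ with $v\in\Sigma$ has a pole at $s=0$, then
\[
\dim H^1_f(F,W^*(1))=\#\{\tau: k_\tau=k'_\tau\}=\operatorname{ord}_{s=0}L(W,s).
\]
2) In all cases, $H^2(G_{F,S},W^*(1))\simeq\bigoplus_{v\in S}H^2(F_v,W^*(1))$ for each finite set $S$ containing the places dividing $p$ and the levels.
\end{corollary}

For $F=\Q$, write $W_f$ for the cohomological representation attached to a newform $f$ of level $N_f$ and nebentypus $\varepsilon_f$.

\begin{corollary}\label{cor2}
Let $f$ and $g$ be non-CM newforms of the same weight $k\geqslant2$ which are not twists of each other, and put $V_{f,g}=W_f\otimes W_g(k)$. Assume that $\varepsilon_f\varepsilon_g$ has odd order, that $p\nmid N_fN_g$, and that either $\varepsilon_f$ is primitive modulo $N_f$ or $(N_f,N_g)=1$. Then
\[
H^1_f(\Q,V_{f,g}^*(1))=0,\qquad \dim H^1_f(\Q,V_{f,g})=1.
\]
\end{corollary}

For example, this applies to any two distinct eigenforms of level one and of the same weight, at every prime $p$. Primitivity of $\varepsilon_f$ and good reduction at $p$ are assumed in \cite{BH}. Thus condition \textbf{C4)} holds for every pair considered there which satisfies \textbf{H1--2)}, whether or not the $p$-adic $L$-function has an extra zero.

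We do not prove that the Beilinson--Flach class is non-zero, nor that $H^1_f(\Q,V_{f,g})$ injects into the local cohomology at $p$. The method also leaves open the case where $\varepsilon_f\varepsilon_g$ has even order.

\subsection{Outline of the proof}
We use no Euler system for $W$. Write $W^*(1)=V_1\otimes V_2$ with $V_1=\rho$ and $V_2=\rho'^*(1)$. For a CM extension $K/F$ and suitable Hecke characters $\chi$, CM points on a Shimura curve give Heegner classes
\[
x_\chi\in H^1(K,V_1\otimes\chi^{-1}),\qquad y_{\chi^{-1}}\in H^1(K,V_2\otimes\chi).
\]
A class $c$ in the kernel considered in Theorem I can be paired with their cup product. This gives a number $(c,x_\chi,y_{\chi^{-1}})$, and the proof has three parts.

First, all these numbers vanish. We assemble them into the Fourier coefficients of a holomorphic Hilbert--Siegel cusp form of genus two. This is a version, with coefficients, of Kudla's generating series of special zero-cycles on a product of two curves. The standard $L$-function of this form is $\zeta_F(s)L(W,s)$, which has a pole at $s=1$. Hence the form is a theta lift from a quaternary quadratic space, as Yoshida lifts are. But the local invariants of that space would violate the product formula, so the form is zero.

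Secondly, we let $\chi$ vary in a tamely ramified family and take a derivative in the manner of Kolyvagin \cite{Ko}. Modulo $p^N$, the derivative is the product of the values of $c$, $x_\chi$ and $y_{\chi^{-1}}$ at a Frobenius element. By the Chebotarev theorem, one of these three classes is zero.

It remains to choose $\chi$ so that both Heegner classes are non-zero. This is possible by the following form of Mazur's conjecture, which holds in all weights and for all $p$ (see Theorem~\ref{mazur} for the precise statement).

\begin{ThII}
Assume that $F\neq\Q$ and that the discrete series places of $\rho$ split in $K$. Let $\fl\nmid 2p$ be a place unramified in $K$, with $F_\fl=\Q_\ell$. Then the Heegner class $x_{\chi\vartheta}$ is non-zero for all but finitely many characters $\vartheta$ of the anticyclotomic $\Z_\ell$-extension of $K$ unramified outside $\fl$.
\end{ThII}

In weight two, results of this type are due to Cornut and Vatsal \cite{CV,CV2}. Their equidistribution theorem, and the idea of averaging over Galois conjugates of $\vartheta$, are the basis of our proof. In higher weight over $\Q$, with $p$ split in $K$, see \cite{Bu,CH}.

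The construction of the Siegel form also relies on known ideas. The reduction to Fourier--Jacobi coefficients is due to W.~Zhang \cite{Zh}. We derive a Gross--Kohnen--Zagier theorem with coefficients by the embedding method of Yuan, Zhang and Zhang \cite{YZZ} (see also \cite{Ku}). The automatic convergence of formal Fourier--Jacobi series over $\Q$ is a theorem of Bruinier and Raum \cite{BR}, and we adapt Pollack's proof of it \cite{Po} to totally real fields.

\subsection{The plan of the paper}
Section 1 defines the triple product and computes its derivative. Section 2 recalls the facts we need about Shimura curves and studies the local properties of the universal classes. Heegner classes are introduced in Section 3, where Theorem II is proved. Section 4 treats zero-cycles on a curve. In Section 5 we construct the Siegel form and show that it vanishes. Theorem I and its corollaries are proved in Section 6.

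\section{Triple products}

\subsection{Notation and conventions}
We fix an isomorphism $\overline\Q_p\simeq\C$. Coefficients lie in a finite extension $E/\Q_p$ with ring of integers $O$, which we enlarge when necessary. All cohomology is continuous, and Frobenius elements are arithmetic.

A representation $A$ of the Galois group of a number field $L$ is \emph{pure} of a given weight if it is geometric and its Weil--Deligne representations at all finite places are pure of that weight. For $w\nmid p$ we put $H^1_e(L_w,A)=0$ and $H^1_g(L_w,A)=H^1(L_w,A)$. Under local duality, $H^1_f$ is orthogonal to $H^1_f$, and $H^1_e$ to $H^1_g$ \cite{BK}. If $A$ is pure of weight $-1$, then $H^1_e(L_w,A)=H^1_g(L_w,A)$ for all $w$.

\subsection{The triple product}
\subsubsection{}
Let $A_1,A_2$ be pure of weight $-1$, and let $x,y$ be cocycles with classes in $H^1_g(L_w,A_1)$ and $H^1_g(L_w,A_2)$. Put $\mathsf B_w=\mathbf B_\cris^{\varphi=1}$ if $w\mid p$, and $\mathsf B_w=\Q_p$ otherwise. Then $x=da$ and $y=db$ for unique $a\in A_1\otimes\mathsf B_w$ and $b\in A_2\otimes\mathsf B_w$. We call a cochain $u\in C^1(L_w,A_1\otimes A_2)$ \emph{admissible} for $(x,y)$ if
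\[
u-a\cup y\in d(A_1\otimes A_2\otimes\mathsf B_w).
\]
Such a cochain satisfies $du=x\cup y$. Two of them differ by a cocycle whose class lies in $H^1_e$.

Admissible cochains exist. This is clear if $w\nmid p$. If $w\mid p$, choose $a_0\in\mathbf D_\dR(A_1)$ congruent to $a$ modulo $\mathbf B_\dR^+$. By the fundamental exact sequence, there is $m\in A_1\otimes A_2\otimes\mathsf B_w$ congruent to $a_0\otimes b$. Then $a\cup y-dm$ has coefficients in $\mathsf B_w\cap\mathbf B_\dR^+=\Q_p$.

\subsubsection{}
Now let $x,y,c$ be global cocycles with classes in $H^1_g(L,A_1)$, $H^1_g(L,A_2)$ and $H^1_f(L,(A_1\otimes A_2)^*(1))$. Let $S$ be a finite set of finite places, containing those above $p$, outside which everything is unramified. Since $H^3(G_{L,S},E(1))=0$, we can write $c\cup x\cup y=d\epsilon$. Choose admissible cochains $u_w$ and define
\begin{equation}\label{triple}
(c,x,y)_L=\sum_{w\in S}\operatorname{inv}_w(c\cup u_w+\epsilon)\in E.
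\end{equation}
This is a cup product of Selmer classes, in the spirit of \cite{Ne}. It is independent of $\epsilon$ by the reciprocity law, and it does not change when $S$ is enlarged. Any $u_w$ may be modified by a cocycle with class in $H^1_f$, since $c$ is orthogonal to it.

The value depends only on the three cohomology classes. Indeed, adding $d\alpha$ to $x$ adds $\alpha\cup y$ to $u_w$ and $-c\cup\alpha\cup y$ to $\epsilon$, and similar formulas hold for $y$ and $c$. Restriction to a finite extension multiplies the value by the degree.

\subsection{The derivative formula}\label{secder}
Let $K$ be a totally imaginary field, and let $A_1,A_2,c,S$ be as above, with $L=K$. Fix stable lattices $A_i^\circ$, and suppose that $c$ takes values in $(A_1^\circ\otimes A_2^\circ)^*(1)$.

Let $n>p$ be a power of $p$. Let $\fq\notin S$ be a prime such that $\Fr_\fq$ acts trivially on $\mu_n$ and on $A_i^\circ/n$. Let $\kappa\colon G_K\to\Gamma$ be a homomorphism onto a cyclic group of order $n$ which is unramified outside $\fq$, totally ramified at $\fq$, and trivial on the decomposition groups at $S$. Put $R=O[\Gamma]$, with augmentation ideal $I$ and norm element $N_\Gamma$.

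Let $x'$ and $y'$ be cocycles of $G_{K,S\cup\{\fq\}}$ with values in $A_1^\circ\otimes R(\kappa)$ and $A_2^\circ\otimes R(\kappa^{-1})$, whose classes lie in $H^1_g$ at $p$. Assume:
\begin{itemize}
\item[a)] The images of $x'$ and $y'$ under the augmentation are divisible by $n$ as cochains.
\item[b)] On the decomposition group at $\fq$ we have $x'=x^\ur+d\alpha$ and $y'=y^\ur+d\beta$. Here $x^\ur,y^\ur$ are unramified cocycles with values in $A_i^\circ\otimes N_\Gamma$, and $\alpha,\beta$ lie in $A_i^\circ\otimes R$.
\end{itemize}
Denote by $\alpha_0\in A_1^\circ$ and $\beta_0\in A_2^\circ$ the augmentations of $\alpha$ and $\beta$.

\begin{proposition}\label{derivative}
There is a constant $C$, depending only on $K,S,A_1^\circ,A_2^\circ$, with the following property. If $(c,\vartheta(x'),\vartheta(y'))_K=0$ for every character $\vartheta$ of $\Gamma$, then
\[
p^C\langle c(\Fr_\fq),\alpha_0\otimes\beta_0\rangle\equiv0\pmod n.
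\]
\end{proposition}

\begin{proof}
We evaluate (\ref{triple}) with coefficients in $R[1/p]$. By hypothesis the result is zero. Put $\mathfrak a=(n,I)$ and $J=(n/p,I^2)$. Then $J$ contains $\mathfrak a^2$ and $N_\Gamma$. Moreover $R/J=(O/(n/p))[X]/(X^2)$, where $1+X$ is a generator of $\Gamma$.

By a), the cocycles $x'$ and $y'$ take values in $A_i^\circ\otimes\mathfrak a$. As $K$ is totally imaginary, we can choose $\epsilon$ with values in $\mathfrak a^2(1)$.

Let $w\in S$. The cocycles of $G_{K_w}$ with values in $A_i^\circ$ and class in $H^1_g$ form a free $O$-module $Z_i$ of finite rank. Choose admissible cochains for pairs of basis vectors of $Z_1$ and $Z_2$, and extend bilinearly. The resulting cochains have denominators dividing a fixed power $p^{C_0}$. Since $\kappa$ is trivial at $w$, the restrictions of $x'$ and $y'$ lie in $Z_i\otimes\mathfrak a$. So the term at $w$ belongs to $p^{-C_0}\mathfrak a^2$. It follows that $p^{C_0}$ times the term at $\fq$ belongs to $J$.

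Since $\widehat\Z$ has cohomological dimension one, $x^\ur\cup y^\ur=du^\ur$ for an unramified cochain $u^\ur$ with values in $A_1^\circ\otimes A_2^\circ\otimes N_\Gamma$. The cochain
\[
u_\fq=u^\ur+\alpha\cup y'-x^\ur\cup\beta
\]
differs from an admissible one by an unramified cocycle and a coboundary, so we may use it in (\ref{triple}). Write $\kappa\equiv1+\kappa_1X\pmod J$. Then
\[
u_\fq\equiv\alpha\cup d\beta\equiv-\kappa_1X\cdot\alpha_0\otimes\beta_0\pmod J.
\]
Now $c$ is unramified at $\fq$, while $\kappa_1$ is totally ramified. Hence, up to a unit, the term at $\fq$ is congruent to $X\langle c(\Fr_\fq),\alpha_0\otimes\beta_0\rangle$ modulo $J$. We can take $C=C_0+1$.
\end{proof}

\section{Shimura curves and $p$-adic representations}

\subsection{Notation and conventions}
\subsubsection{}
In Sections 2--5, we assume that $d=[F:\Q]$ is odd and greater than $1$, that \textbf{H1)} holds, and that $\det\rho=\det\rho'$. Let $\A$ be the ring of adeles of $F$. Fix $\overline F\subset\C$, with complex conjugation $\iota\in G_F$ and induced real place $\tau_1$. The absolute \'etale cohomology of a variety over $F$ means the direct limit, over $N$, of the cohomology of its models over $O_F[1/N]$.

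Let $B$ be the quaternion algebra over $F$ ramified exactly at the real places $\tau\neq\tau_1$. Thus $\widehat B=B\otimes_F\A_f=M_2(\A_f)$. For a sufficiently small open compact subgroup $U\subset\widehat B^\times$, let $X_U$ be the Shimura curve with complex points
\[
B^\times\backslash\bigl((\C-\R)\times\widehat B^\times/U\bigr).
\]
It is smooth and projective over $F$. Put $X=\varprojlim X_U$. On the set of geometric connected components of $X$, the group $G_F$ acts transitively and $\SL_2(\A_f)$ acts trivially. We use the following facts; see \cite{Ca1}, \cite[\S3]{CV} and \cite{MS}.
\begin{itemize}
\item[\textbf{S1)}] Let $K\subset B$ be a CM extension of $F$, and let $z\in\C-\R$ be fixed by $K^\times$. The CM points $[z,g]$ are defined over $K^\ab$, and $\sigma_t[z,g]=[z,tg]$ for $t\in\widehat K^\times$. Here $t\mapsto\sigma_t$ sends uniformizers to arithmetic Frobenius elements. This fixes the sign in the canonical model and the embedding $K\subset\overline F$. Moreover $\iota[z,g]=[\bar z,g]$.
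\item[\textbf{S2)}] If $U_v=\GL_2(O_v)$, then $X_U$ has a smooth proper model over $O_v$. If $U_v$ is a principal congruence subgroup, it has a regular proper model, finite over the smooth one. The action of $\widehat B^\times$ extends to this system of models, and the transition maps away from $v$ are \'etale.
\item[\textbf{S3)}] Let $U_q=\GL_2(O_q)$. Let $T_q$ be the correspondence attached to $\eta=\mathrm{diag}(\varpi_q,1)$, and let $S_q$ be the action of the scalar $\varpi_q$. Then $T_q$ has a regular model with special fibre $\Fr_q+S_q\,{}^t\Fr_q$, compatibly with the level away from $q$. If $q$ is inert in $K$, the points $[z,g]$ have supersingular reduction. On supersingular points $\Fr_q^2=S_q$.
\end{itemize}

\subsubsection{}
Let $\Lambda$ be an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}B^\times$ on which $F^\times$ acts by a power of the norm. It defines a $p$-adic local system $\LL$ on $X_U$, which is trivialized on $X$. Let $\pi$ be an irreducible representation of $\widehat B^\times$ occurring in $H^1(X_{\overline F},\LL)$, with central character $\omega$. Put
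\[
V_\pi=\Hom_{\widehat B^\times}\bigl(\pi,H^1(X_{\overline F},\LL)\bigr)^*.
\]
This representation is two-dimensional, odd, pure, and compatible with the local Langlands correspondence at every finite place \cite{Ca2,Sa}. The fibres of $\LL\otimes V_\pi$ at CM points are pure of weight $-1$. By \textbf{S3)}, the eigenvalue $a_q$ of $T_q$ on $\pi$ satisfies
\begin{equation}\label{ES}
a_q=\Fr_q+Nq\cdot\omega(\varpi_q)\,\Fr_q^{-1}\quad\text{on }V_\pi.
\end{equation}

By the Jacquet--Langlands correspondence, we can choose $(\Lambda_i,\pi_i)$ for $i=1,2$ such that $V_i=V_{\pi_i}$ is given by $V_1=\rho$ and $V_2=\rho'^*(1)$. Put
\[
V=V_1\otimes V_2=W^*(1),\qquad \Lambda=\Lambda_1\otimes\Lambda_2,\qquad \LL=\LL_1\otimes\LL_2.
\]
The equality $\det\rho=\det\rho'$ means that $\omega_1\omega_2=1$. In particular, the centre acts trivially on $\Lambda$.

\subsection{Galois images}
By \textbf{H1)} and Goursat's lemma, the Zariski closure of the image of $G_F$ in $\GL(V_1)\times\GL(V_2)$ contains $\SL_2\times\SL_2$. Let $\Omega$ be the maximal metabelian extension of $F$. It contains $K^\ab$ for every quadratic extension $K/F$. The image of $G_\Omega$ is Zariski dense in $\SL_2\times\SL_2$. Hence $V_1,V_2,W$ are absolutely irreducible and pairwise non-isomorphic as $G_\Omega$-modules.

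In particular they have no invariants. So restriction to $\Omega$ is injective on their first cohomology over any subfield, also after twisting by a character trivial on $G_\Omega$. Fix stable lattices $V_i^\circ$, and a constant $C_1$ such that $p^{C_1}$ kills the finite groups $H^0(\Omega,V_i/V_i^\circ)$. Let $H\subset G_\Omega$ be the kernel of the action on $V_1\oplus V_2$.

\begin{lemma}\label{image}
1) Let $x_j\in H^1(\Omega,M_j)$ be finitely many classes, with $M_j\in\{V_1,V_2,W\}$. Assume that the classes with the same coefficients are linearly independent. Then the image of the homomorphism $(x_j)\colon H\to\bigoplus M_j$ spans the target.

2) For $h\in H$ one has $x_j((\iota h)^2)=x_j(h)+\iota\,x_j^\iota(h)$, where $x_j^\iota$ is the conjugate class. If $0\neq x\in H^1(\Omega,V_i)$, then $x((\iota h)^2)\neq0$ for some $h\in H$.
\end{lemma}

\begin{proof}
1) The $p$-adic Lie group $G_\Omega/H$ has semisimple Lie algebra, so $H^1(G_\Omega/H,M_j)=0$ and restriction to $H$ is injective. The span of the image is a $G_\Omega$-submodule. If it were proper, Schur's lemma would give a linear relation between the $x_j$.

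2) The formula follows from $(\iota h)^2=(\iota h\iota)h$. If $x$ and $x^\iota$ are independent, apply 1). If $x^\iota=bx$, then $x((\iota h)^2)=(1+b\iota)x(h)$, and $1+b\iota\neq0$ because $V_i$ is odd.
\end{proof}

\subsection{Universal classes}
\subsubsection{}\label{aux}
Let $v_0\nmid p$ be a place at which $\pi_1$ and $\pi_2$ are unramified, and put $G_0=\SL_2(F_{v_0})$. Let $\mathsf R$ be the spherical Hecke operator of $G_0$ which sums over the vertices at distance two in the tree. Its eigenvalue $b_i$ on $\pi_i$ determines the trace of $\Fr_{v_0}$ on $\mathrm{ad}\,V_i$. So $b_1\neq b_2$ for infinitely many $v_0$; we call these places \emph{auxiliary}.

There is no non-zero $G_0$-invariant linear form on $\pi_i$. Moreover $\mathsf R$ is self-adjoint for every $G_0$-invariant bilinear form on $\pi_1\times\pi_2$. If $v_0$ is auxiliary, such a form therefore vanishes on pairs of vectors that are spherical at $v_0$.

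\subsubsection{}
A vector $\phi\in\pi_1^U$ defines a Galois invariant element of $H^1(X_{U,\overline F},\LL_1)\otimes V_1$. On $H^0(X_{U,\overline F},\LL_1)$, the operator $\mathsf R$ acts by its degree, which differs from $b_1$. By the Hochschild--Serre spectral sequence, these elements have a unique $\widehat B^\times$-equivariant system of lifts
\[
\bx(\phi)\in H^1(X_U,\LL_1\otimes V_1).
\]
We define $\by(\phi)\in H^1(X_U,\LL_2\otimes V_2)$ for $\phi\in\pi_2^U$ in the same way. The fibre of $\bx(\phi)$ at a point $P\in X(L)$ lies in $\Lambda_1\otimes H^1(L,V_1)$, and
\begin{equation}\label{equiv}
\bx(\phi)_{Pg}=g_p^{-1}\,\bx(g\phi)_P\qquad(g\in\widehat B^\times).
\end{equation}

\subsection{Local properties of the universal classes}\label{seclocal}
Fix $\phi_i\in\pi_i^U$ and write $\bx=\bx(\phi_1)$, $\by=\by(\phi_2)$. Let $v$ be a finite place and $k=F_v$. For a smooth proper $k$-scheme $Y$ with a local system $M$, we define a complex $\mathsf C(Y,M)$ in three cases:
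\begin{itemize}
\item[a)] $v\nmid p$ and both $\pi_{i,v}$ are in the principal series: $\mathsf C(Y,M)=R\Gamma(Y_{k^\ur},M)$;
\item[b)] $v\mid p$: $\mathsf C(Y,M)=R\Gamma(Y^{\mathrm{an}}_{\text{pro\'et}},M\otimes\mathbf B_\dR)$;
\item[c)] $v\mid p$ and both $\pi_{i,v}$ are unramified: $\mathsf C(Y,M)=R\Gamma(Y^{\mathrm{an}}_{\text{pro\'et}},M\otimes\mathbf B_\cris)$.
\end{itemize}
Here $\mathbf B_\dR$ and $\mathbf B_\cris$ are the period sheaves. The kernel of $H^1(k,V)\to H^1\mathsf C(k,V)$ is $H^1_f$, $H^1_g$ and $H^1_f$ respectively. By the primitive comparison theorems \cite{Sch,TT}, the direct image along $Y\to\operatorname{Spec}k$ commutes with tensoring by these sheaves. Hence, in all three cases,
\begin{equation}\label{prim}
\mathsf C(Y,M)=\mathsf C\bigl(k,R\Gamma(Y_{\bar k},M)\bigr).
\end{equation}

\begin{lemma}\label{local}
Let $U$ be small enough. In each of the three cases there is a cochain $w\in\mathsf C^1(X_{U,k},\LL\otimes V)$ with $dw=\bx\cup\by$ and with the following property. For every closed point $P$ of $X_{U,k}$ one has $\bx_P=da$ and $\by_P=db$ in $\mathsf C(P,-)$, and $w_P-a\cup\by_P$ is a coboundary.

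In particular, the fibres of $\bx$ and $\by$ lie in $H^1_g$.
\end{lemma}

\begin{proof}
We can assume that each $U_v$ is maximal or a principal congruence subgroup. Let $\mathscr X$ be the model of \textbf{S2)}, with special fibre $\mathscr X_s$. Put $M_i=\LL_i\otimes V_i$. In each case we have a second complex $\mathsf D$, with a map $\mathsf D\to\mathsf C$ compatible with products and pullbacks.

a) Inertia acts on $V_i$ through characters of $O_v^\times$. For small $U_v$, these become trivial over the fields of constants of $X_{U,k}$. So $M_i$ extends to $\mathscr X$. Let $\mathsf D$ be the \'etale cohomology complex of $\mathscr X\otimes O_{k^\ur}$.

b) The systems $M_i$ are de Rham \cite{LZ}. Let $\mathsf D$ be the de Rham cohomology complex of the associated connections. It maps to $\mathsf C$ by the Poincar\'e lemma \cite{Sch}.

c) At maximal level at $v$, the fibre of $\LL_i$ at any closed point, restricted to inertia, is a tensor construction on the Tate module of Carayol's $p$-divisible group \cite{Ca1}. It is therefore crystalline. By \cite[Theorem 1.1]{GY}, $M_i$ is associated with a convergent $F$-isocrystal on the special fibre of the smooth model. Let $\mathsf D$ be the convergent cohomology complex of $\mathscr X_s$ with coefficients in the pullbacks of these isocrystals. It maps to the crystalline cohomology of $\mathscr X/p$, and from there to $\mathsf C$ by evaluation on the thickenings $\mathbf A_\cris$.

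For a point, $\mathsf D$ has cohomology only in degree zero. Choose an auxiliary place $v_0\neq v$ with $U_{v_0}$ maximal. We let $G_0$ act by passing to the limit over the level at $v_0$. It preserves each connected component of the geometric special fibre. The number of irreducible components in such a component stays bounded in the limit, because $\mathscr X$ has bounded degree over the smooth model. Note also that a finite-dimensional smooth representation of $G_0$ is trivial.

We claim that $\bx$ and $\by$ lift $G_0$-equivariantly to $H^1\mathsf D$. In case a), the map $H^1\mathsf D\to H^1\mathsf C$ is injective. By purity of the branch locus, its cokernel embeds in the sum of the spaces of residues along the irreducible components. So $G_0$ acts trivially on the cokernel.

In case b), and in case c) at maximal level at $v$, the comparison theorems \cite{Sch,GR} identify $H^1\mathsf D$ with $(H^1(X_{U,\bar k},M_i)\otimes\mathbf B)^{G_k}$. So $H^1\mathsf D\to H^1\mathsf C$ is injective, and its cokernel comes from $H^0(X_{U,\bar k},M_i)$. Again $G_0$ acts trivially on it. The claim now follows from \S\ref{aux}. For general $\phi_i$ in case c), write $\phi_i$ as a sum of $\GL_2(k)$-translates of vectors spherical at $v$, and pull back their lifts along the corresponding maps of models.

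Denote the lifts by $x_0$ and $y_0$. The group $H^2\mathsf D(\LL\otimes V)$ is a sum, over the irreducible components of a proper curve, of spaces of bounded dimension. Hence $G_0$ acts trivially on it, and \S\ref{aux} gives $x_0\cup y_0=dw_0$ in $\mathsf D$. In $\mathsf C$, write $\bx=x_0+d\mathbf a$ and $\by=y_0+d\mathbf b$. Then
\[
w=w_0+\mathbf a\cup\by-x_0\cup\mathbf b
\]
satisfies $dw=\bx\cup\by$. It has the required property at $P$ because $H^1\mathsf D(P,-)=0$.
\end{proof}

\section{Heegner classes}

In this section $\pi,\Lambda,\LL,V,\omega$ stand for the objects with index $1$. Everything applies equally to the index $2$.

\subsection{Definition}
Let $K\subset B$ and $z$ be as in \textbf{S1)}. Let $e\in\Lambda^*$ be an eigenvector of $K^\times$, with algebraic character $\nu$. Put $x(\phi)=e(\bx(\phi)_{[z,1]})\in H^1(K^\ab,V)$. By (\ref{equiv}),
\[
\sigma_t\,x(\phi)=\nu(t_p)\,x(t\phi)\qquad(t\in\widehat K^\times).
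\]
A character $\chi$ of $\Gal(K^\ab/K)$ is \emph{of type $\nu$} if $\chi^{\mathrm{sm}}(t)=\chi(\sigma_t)\nu(t_p)^{-1}$ is locally constant and restricts to $\omega$ on $\A_f^\times$. Such characters exist, because $\omega\nu=1$ on $F^\times$ and $K^\times/F^\times$ is discrete and cocompact in $\widehat K^\times/\A_f^\times$.

We get a finite decomposition into Galois eigenvectors
\[
x(\phi)=\sum_{\chi\text{ of type }\nu}x_\chi(\phi),\qquad x_\chi(t\phi)=\chi^{\mathrm{sm}}(t)x_\chi(\phi).
\]
Suppose that $U$ fixes $\phi$ and that $\chi^{\mathrm{sm}}$ is trivial on $U\cap\widehat K^\times$. Let $L/K$ be the field of definition of $[z,1]\in X_U$. Then $x(\phi)$ comes from a class $x_L\in H^1(L,V\otimes\chi^{-1})$, and we identify
\[
x_\chi(\phi)=[L:K]^{-1}\mathrm{cor}_{L/K}(x_L)\in H^1_g(K,V\otimes\chi^{-1}).
\]
These are the \emph{Heegner classes}. For $\pi_2$ we denote them by $y_\chi(\phi)$.

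\subsection{The Euler system relations}
Fix a $U$-stable lattice in $\Lambda$ on which $e$ is integral, and put $A^\circ=V^\circ\otimes\chi^{-1}$. Let $S$ contain the places dividing $p$, the level, and the discriminant of $K/F$, as well as those where $O_{K,v}\not\subset M_2(O_v)$. The integral cohomology $H^1(X_U,\LL^\circ\otimes V^\circ)$ has finite torsion. So, after multiplying $\phi$ by a power of $p$, we can assume that $\bx(\phi)$ is an integral class which is an eigenvector of $T_q$ and $S_q$ for all $q\notin S$. Let $x$ be a cocycle with values in $A^\circ$ representing $\mathrm{cor}_{L/K}(x_L)$.

\begin{lemma}\label{euler}
Let $q\notin S$ be inert in $K$, with $Nq\equiv-1\pmod n$. Assume that $\fq=qO_K$ splits completely in $L$ and that $\Fr_\fq$ is trivial on $A^\circ/n$. Let $\kappa$ be as in Section \ref{secder} and trivial on $\A_f^\times$. Then there is a cocycle $x'$ satisfying conditions a) and b) of that section, such that each $\vartheta(x')$ is a multiple of a Heegner class and
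\[
\alpha_0\equiv\Fr_q\,x(\Fr_\fq)\pmod n.
\]
Here $\Fr_q$ acts through $V^\circ$.
\end{lemma}

\begin{proof}
Put $m=Nq+1$. The point $[z,\eta]\in X_U$ is defined over a cyclic extension $L'/L$ of degree $m$, totally ramified above $\fq$, and $\kappa$ is trivial on $G_{L'}$. Its conjugates over $L$ form the divisor $T_q[z,1]$. Let $x_{L'}\in H^1(L',A^\circ)$ be the class at this point. Put
\[
x'=\mathrm{cor}_{L'/K}(x_{L'}\otimes1)\in H^1(K,A^\circ\otimes R(\kappa)).
\]
Its specializations are multiples of Heegner classes of the vector $\eta\phi$. Its augmentation is $a_qx$, and we choose the cocycle $x'$ so that this equality holds for cocycles.

On $A^\circ$ we have $\Fr_\fq=\omega(\varpi_q)^{-1}\Fr_q^2$. So (\ref{ES}) reads $a_q=\Fr_q(1+Nq\,\Fr_\fq^{-1})$. This is divisible by $n$, which proves a).

By \textbf{S3)}, the reduction of $[z,t\eta]$ is the image under $\Fr_q$ of the reduction of $[z,t]$. The class $\bx(\phi)$ extends to the smooth model at $q$. Hence, at each prime above $\fq$, the class $x_{L'}$ is the restriction of the unramified class $\Fr_q\circ x_L$. Taking corestrictions gives b), with
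\[
x^\ur(\Fr_\fq)=(m/n)\,\Fr_q\,x(\Fr_\fq)\otimes N_\Gamma.
\]
Apply the augmentation to $x'=x^\ur+d\alpha$ and evaluate at $\Fr_\fq$. We find
\[
(\Fr_\fq-1)\alpha_0=(a_q-m\Fr_q)\,x(\Fr_\fq)=-Nq\,\Fr_q\Fr_\fq^{-1}(\Fr_\fq-1)\,x(\Fr_\fq).
\]
The operator $\Fr_\fq-1$ is injective by purity, and the congruence follows.
\end{proof}

\subsection{Non-vanishing}

\begin{lemma}\label{one}
Let $0\neq\phi\in\pi$. Every geometric connected component of $X$ contains a CM point $P$ with $\bx(\phi)_P\neq0$ in $\Lambda\otimes H^1(\Omega,V)$.
\end{lemma}

\begin{proof}
Since $G_F$ permutes the components transitively, it suffices to find one such point. Suppose there is none. We can view $\bx=\bx(\phi)$ as an integral class on a smooth proper model $\mathscr X$ of $X_U$ over some $O_F[1/N]$. Its fibre at every closed CM point of $X_U$ is then torsion, hence killed by $p^{C_1}$.

Let $q\nmid N$. The fixed point scheme of $T_q$ is locally defined by one equation in a regular scheme of dimension two. By \textbf{S3)}, its special fibre is finite and maps onto a set containing $\mathscr X(O_F/q)$. So it is flat, and every point of $\mathscr X(O_F/q)$ is the reduction of a fixed point $[z',g]$ in characteristic zero. Such a point is a CM point, since $z'$ is fixed by an element of $B^\times$ whose norm has odd valuation at $q$. By purity, restriction to a finite extension of the residue field is injective on the first cohomology of the fibre of $\LL^\circ\otimes V^\circ$. Hence $p^{C_1}$ kills the fibre of $\bx$ at every point of $\mathscr X(O_F/q)$.

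On the other hand, $\bx$ is geometrically non-zero, and the geometric monodromy group of $\LL$ has semisimple Lie algebra. So the geometric fundamental group contains an element $\gamma$ which acts trivially on $\LL\otimes V$ and has $\bx(\gamma)\neq0$. Let $n$ be any power of $p$. By the Chebotarev theorem for $\mathscr X$, there is a point of some $\mathscr X(O_F/q)$ whose Frobenius is conjugate to $\gamma$ in the finite quotient defined by $\bx$ modulo $n$. This gives $p^{C_1}\bx(\gamma)\equiv0\pmod n$ for all $n$, a contradiction.
\end{proof}

Let $\fl\nmid2p$ be a place unramified in $K$, with $F_\fl=\Q_\ell$. Let $K^c$ be the restricted product, over $v\neq\fl$, of the groups $K_v^\times$ for $v$ non-split and $F_v^\times O_{K,v}^\times$ for $v$ split. Then
\[
\mathcal G=\widehat K^\times/K^\times F_\fl^\times K^c\simeq\Delta\times\Z_\ell
\]
with $\Delta$ finite. The quotient $\mathcal G/\Delta$ is the Galois group of the anticyclotomic $\Z_\ell$-extension of $K$ unramified outside $\fl$.

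\begin{theorem}\label{mazur}
Assume that every finite place at which $\pi$ is in the discrete series splits in $K$. Let $\chi$ be of type $\nu$. Then the map $x_{\chi\vartheta}\colon\pi\to H^1(K,V\otimes(\chi\vartheta)^{-1})$ is non-zero for all but finitely many characters $\vartheta$ of finite order of $\mathcal G/\Delta$.
\end{theorem}

\begin{proof}
1) We can assume that $K_\fl=\Q_\ell[j]$, where $j=\left(\begin{smallmatrix}0&1\\b&0\end{smallmatrix}\right)$ and $b$ is a unit. Put $g_s=\mathrm{diag}(\ell^s,1)\in\GL_2(F_\fl)$. Choose representatives $t_\delta\in\widehat K^\times$ of the elements $\delta\in\Delta$, with $t_1=1$.

An idele is \emph{$\fl$-rational} if its $\fl$-component lies in $K^\times F_\fl^\times$. The $t_\delta$ are pairwise distinct modulo such ideles. Indeed, suppose that $t_\fl=1$ and $t^a\in\gamma F_\fl^\times K^c$ with $\gamma\in K^\times$ and $a\geqslant 1$. Looking at $\fl$ we get $\gamma\in F^\times$. So $t^a\in K^c$, and therefore $t\in K^c$.

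The theorem of Cornut and Vatsal \cite[Corollary 2.10 and \S3]{CV} thus gives the following statement.
\begin{itemize}
\item[(CV)] Fix a level $U$, and a place $q\neq\fl$ inert in $K$ with $U_q$ maximal. Let $s$ be large, and let $(P_\delta)_{\delta\in\Delta}$ be supersingular points of $X_U$ at $q$. Suppose that for some $t\in\widehat K^\times$ each $P_\delta$ lies in the geometric connected component of $[z,tt_\delta g_s]$. Then $t$ can be chosen so that each $P_\delta$ is the reduction of $[z,tt_\delta g_s]$.
\end{itemize}

2) Suppose that $x_{\chi\vartheta}=0$ for infinitely many $\vartheta$. Fix $E$ containing $\mu_\ell$ and the values of $\chi$, and let $\ell^r$ be the order of $\mu_{\ell^\infty}(E)$. Let $\mathcal G_s\subset\mathcal G$ be the image of $1+\ell^s\Z_\ell j$. For each of our characters of large order, let $s$ be minimal such that $\vartheta$ is trivial on $\mathcal G_s$. Then $u\mapsto\vartheta(1+\ell^suj)$ is a faithful character of $\ell^{-r}\Z_\ell/\Z_\ell$. Passing to an infinite subset, we can assume that this character $\psi_0$ and the parity of $s$ do not depend on $\vartheta$.

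There is a non-zero $\phi\in\pi$ on which $K^c$ acts by $\chi^{\mathrm{sm}}$, and on which $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ acts by $\psi_0(u)$ for $u\in\ell^{-r}\Z_\ell$. At $\fl$ and at the split places, this follows from the Kirillov model. At a non-split place, a principal series contains every character of $K_v^\times$ extending its central character. For large $s$, the identity
\[
g_s^{-1}(1+\ell^suj)g_s=\begin{pmatrix}1&u\\ \ell^{2s}bu&1\end{pmatrix}
\]
shows that $x(g_s\phi)$ has components only at characters $\chi\vartheta'$, where $\vartheta'$ is a character of $\mathcal G$ agreeing with $\vartheta$ on $\mathcal G_{s-r}$.

Those $\vartheta'$ which are trivial on $\Delta$ are the powers $\vartheta^a$ with $a\equiv1\pmod{\ell^r}$. They are conjugate to $\vartheta$ over $E$, so the corresponding components vanish. Averaging over $\Delta$, we get for infinitely many $s$
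\begin{equation}\label{relation}
\sum_{\delta\in\Delta}\chi(\sigma_{t_\delta})^{-1}\,e\bigl(\bx(\phi)_{[z,tt_\delta g_s]}\bigr)=0\quad\text{in }H^1(K^\ab,V),\qquad t\in\widehat K^\times.
\end{equation}

3) Choose $g\in\SL_2(F_\fl)$ with $\phi'=g\phi-\phi\neq0$, and a level $U$ fixing $\phi$ and $g\phi$. We can assume that $\bx(\phi)$ and $e$ are integral. As $t$ varies, the set of components containing a point $[z,tg_s]$ depends only on the parity of $s$. By Lemma \ref{one}, one of these components contains a CM point $P$, for some field $K'$, with $\bx(\phi')_P\neq0$. Translating $P$ by an element of $U_p$ of norm one, we can assume that $e(\bx(\phi')_P)\neq0$, because $\Lambda$ is irreducible. By Lemma \ref{image}, there is $h\in H$ such that
\[
w=e(\bx(\phi')_P)((\iota h)^2)\in V^\circ
\]
is non-zero. Choose a power $n$ of $p$ with $p^{2C_1}w\not\equiv0\pmod n$. Let $U(n)\subset U$ be the kernel of the action on $\Lambda^\circ/n$.

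Choose a place $q$ whose Frobenius equals $\iota h$ in a sufficiently large finite Galois extension of $F$. Then $q$ is inert in $K$ and $K'$, and $\Fr_q^2$ is trivial on $V^\circ/n$. Moreover $S_q$ acts trivially on $X_{U(n)}$, since $q$ splits in the totally real class field attached to $U(n)\cap\A_f^\times$. So the supersingular points are fixed by $\Fr_q^2$. Evaluating the fibres of $e(\bx(\phi))$ at $\Fr_q^2$ gives a function $\Phi$ on these points, with values in $V^\circ/n$. By the choice of $q$,
\[
\Phi(Pg)-\Phi(P)=w\bmod n.
\]

The points in (\ref{relation}), viewed on $X_{U(n)}$, are defined over an abelian extension $L/K$ in which $\fq$ splits completely. The integer $p^{C_1}$ kills both the torsion of $H^1(K^\ab,V^\circ)$ and the kernel of $H^1(L,V^\circ/n)\to H^1(K^\ab,V^\circ/n)$. Hence
\[
p^{2C_1}\sum_{\delta\in\Delta}\chi(\sigma_{t_\delta})^{-1}\Phi([z,tt_\delta g_s])=0\qquad\text{for all }t.
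\]
The points $P$ and $Pg$ lie in the same component. For large $s$, (CV) gives two values of $t$ for which the reductions with $\delta\neq1$ agree, while those with $\delta=1$ are the reductions of $P$ and $Pg$. Subtracting, we get $p^{2C_1}w\equiv0\pmod n$, a contradiction.
\end{proof}

\section{Zero-cycles with coefficients}

We return to the notation $V=V_1\otimes V_2$ and $\Lambda=\Lambda_1\otimes\Lambda_2$. In Sections 4 and 5, we fix $c\in H^1_f(F,W)$ whose localization lies in $H^1_e(F_v,W)$ for each $v\in\Sigma$.

\subsection{Triple products and cycle classes}
Fix $\phi_i\in\pi_i^U$. Let $D=\sum(P,e_P)$ be a finite sum, where $P$ is a closed CM point of $X_U$ and $e_P\in H^0(P,\LL^*)$. It has a class $\cl(D)$ in the absolute cohomology $H^2(X_U,\LL^*(1))$. Put
\[
\lambda(D)=\sum_P(c\otimes e_P,\bx(\phi_1)_P,\by(\phi_2)_P)_{F(P)}.
\]

\begin{proposition}\label{factor}
If $\cl(D)=0$, then $\lambda(D)=0$.
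\end{proposition}

\begin{proof}
Pulling back $D$ to a smaller level multiplies $\lambda(D)$ by the degree. So we can assume that Lemma \ref{local} applies. Let $f\colon\mathscr X\to\operatorname{Spec}O_{F,S}$ be a smooth model, with $S$ large. Under Poincar\'e duality, $\cl(D)$ corresponds to the evaluation map $\ev_D\colon Rf_*\LL\to E$. This map is therefore null-homotopic, say $\ev_D=d\mathsf h+\mathsf hd$.

The global cochain $u=\mathsf h(\bx\cup\by)\in C^1(G_{F,S},V)$ satisfies $du=\ev_D(\bx\cup\by)$. For $v\in S$, choose admissible cochains at the points of $D\otimes F_v$, and let $u_v\in C^1(F_v,V)$ be their image under $\ev_D$. By Shapiro's lemma we can compute $\lambda(D)$ over $F$, taking $\epsilon=-c\cup u$ in (\ref{triple}). This gives
\[
\lambda(D)=\sum_{v\in S}\operatorname{inv}_v(c\cup r_v),\qquad r_v=[u_v-u]\in H^1(F_v,V).
\]

Consider one of the cases of Section \ref{seclocal}. By (\ref{prim}), the homotopy $\mathsf h$ induces a homotopy on $\mathsf C$. Hence $u=\mathsf h(dw)=\ev_D(w)-d\mathsf h(w)$ in $\mathsf C(F_v,V)$. At a point $P$, both $w_P$ and the admissible cochain are congruent modulo coboundaries to a cochain $a\cup\by_P$ with $da=\bx_P$. The choice of $a$ does not matter, because $\by_P$ is a coboundary. So $r_v$ vanishes in $H^1\mathsf C(F_v,V)$. Thus $r_v\in H^1_f(F_v,V)$ in cases a) and c), and $r_v\in H^1_g(F_v,V)$ for every $v$.

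It follows that the term at $v$ vanishes in cases a) and c), and also for $v\in\Sigma$. At the remaining places, $v\nmid p$ and exactly one of the $\pi_{i,v}$ is in the discrete series. There $H^0(F_v,W)=0$, by irreducibility in the supercuspidal case and by weights in the special case. Hence $H^1_f(F_v,W)=0$, and this term vanishes too.
\end{proof}

\subsection{A Gross--Kohnen--Zagier theorem}
\subsubsection{}\label{mu}
Let
\[
\Pi=(\Lambda_1^*\otimes\pi_1)\otimes(\Lambda_2^*\otimes\pi_2)\otimes_E\C.
\]
The group $(B\otimes_\Q\C)^\times\times\widehat B^\times$, which contains $B^\times$ diagonally, acts on each of the two factors. When no factor is specified, it acts on both. Let $K$ and $z$ be as in \textbf{S1)}. For $e\in\Lambda^*$, let $e^\natural$ be its projection to the invariants of $K^\times$. Define a linear form on $\Pi$ by
\[
\lambda_z(e\otimes\phi_1\otimes\phi_2)=[L:F]^{-1}\bigl(c\otimes e^\natural,\bx(\phi_1)_{[z,1]},\by(\phi_2)_{[z,1]}\bigr)_L,
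\]
where $L$ is any field of definition of $[z,1]\in X_U$. The triple product is invariant under Galois conjugation. So (\ref{equiv}) and \textbf{S1)} give:
\begin{itemize}
\item[i)] $\lambda_{\bar z}=\lambda_z$, and $\lambda_{\gamma z}(\gamma\xi)=\lambda_z(\xi)$ for $\gamma\in B^\times$;
\item[ii)] $\lambda_z$ is invariant under $(K\otimes_\Q\C)^\times\times\widehat K^\times$;
\item[iii)] $\lambda_z((a,1)\xi)=\lambda_z(\xi)$ for $a\in K^\times$.
\end{itemize}

Fix a real form $\BB_\infty\subset B\otimes_\Q\C$ which is a product of $d$ copies of Hamilton's quaternions. Put $\BB=\BB_\infty\times\widehat B$. This quaternion algebra over $\A$ is ramified at an odd number of places, so it does not come from $F$. Let $\BB^0$ be its trace zero part.

Let $\delta\in\BB^0$ have totally positive norm $t\in F$. Then $\delta=g^{-1}\delta_0g$ with $\delta_0\in B$ and $g\in(B\otimes\C)^\times\times\widehat B^\times$. Put
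\[
\mu_\delta(\xi)=\lambda_z(g\xi),\qquad\text{where }\delta_0z=z.
\]
By i) and ii), this is well defined and depends only on the field $F(\delta)\subset\BB$. It satisfies $\mu_{b\delta b^{-1}}(b\xi)=\mu_\delta(\xi)$ for $b\in\BB^\times$.

The elements of norm $t$ form one orbit under $\BB^\times/\A^\times$, with stabilizer $\A_K^\times/\A^\times$. We give this orbit the quotient of a fixed Haar measure by the measure for which $\A_K^\times/K^\times\A^\times$ has volume one.

\subsubsection{}
From now on $\omega$ denotes a Weil representation, formed with an additive character of $\A/F$ which is positive at infinity. A \emph{Gaussian} on $\BB_\infty^0$ is a function $\exp(2\pi i\sum_\tau w_\tau\nr\delta_\tau)$ with $\operatorname{Im}w_\tau>0$.

\begin{proposition}\label{GKZ}
Let $\xi\in\Pi$, and let $\beta=\beta_\infty\otimes\beta_f$ be a Schwartz function on $\BB^0$. Assume that $\beta_\infty$ is a polynomial times a Gaussian, and that $\omega(s)\beta_f(0)=0$ for all $s\in\mathrm{Mp}_2(\A_f)$. Then the series
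\[
\sum_{t\gg0}\int_{\nr\delta=t}\omega(s)\beta(\delta)\,\mu_\delta(\xi)\,d\delta
\]
converges absolutely, and is a right translate of a cusp form on $\SL_2(F)\backslash\mathrm{Mp}_2(\A)$.
\end{proposition}

\begin{proof}
For $r=(r_\tau)$, let $\mathscr H_r$ be the space of harmonic polynomials of multidegree $r$ on $B^0\otimes_\Q\C$. We can assume that $\xi=e\otimes\phi_1\otimes\phi_2$, with $e$ in an irreducible summand $\mathscr H_r^*$ of $\Lambda^*$. Every permitted $\beta_\infty$ is obtained from the functions $P\exp(-2\pi\sum\nr\delta_\tau)$, with $P$ harmonic, by the action of the archimedean metaplectic group and its Lie algebra. So we can assume that $\beta_\infty$ has this form.

By Schur orthogonality, only $P\in\mathscr H_r$ contributes. The series is then a constant multiple of the adelic form, in weight $r+3/2$, of
\[
Z(\beta_f)=\mathrm{vol}(U)\sum_{t\gg0}\lambda(Z_t(\beta_f))\,\mathbf q^t.
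\]
Here $Z_t(\beta_f)$ is the $F$-rational cycle on $X_U$ whose complex uniformization is
\[
\sum_{\delta\in B^0,\ \nr\delta=t}\ \sum_{\delta z=z}\ \sum_{g\in\widehat B^\times/U}\beta_f(g^{-1}\delta g)\,(z,g)\otimes\ev_\delta,
\]
and $\ev_\delta\in\mathscr H_r^*$ is evaluation at $\delta$.

Let $Y$ be the Shimura variety of $\SO(B^0\oplus F^2)$, where $F^2$ carries the sum of two squares. It is a projective threefold over $F$. For compatible small levels there is a map $i\colon X_U\to Y$. Let $\LL'$ be the local system on $Y$ dual to the harmonic polynomials of multidegree $r$ on $B^0\oplus F^2$. These polynomials contain $\mathscr H_r$, which gives a map $i^*\LL'\to\LL^*$.

The special divisor attached to a totally positive vector $y$ carries the section $\ev_y$ of $\LL'$. For $\beta'\in\mathscr S(\A_f^2)$ we thus obtain weighted special divisors $Z'_t(\beta_f\otimes\beta')$, defined over $F$, with coefficients in $\LL'$. Funke and Millson proved that the generating series of their Betti classes is a holomorphic Hilbert modular form of weight $r+5/2$, equivariantly for the Weil representation \cite{FM}. For the adelic statement with coefficients at all real places, see \cite[\S2]{Liu}. The constant terms vanish by our assumption on $\beta_f$.

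The same holds for the classes in $H^2(Y,\LL'(1))$. Indeed, $H^1(Y_{\overline F},\LL')=0$, because the first cohomology of a cocompact lattice in $\SO(3,2)$ vanishes for all finite-dimensional complex coefficients \cite[Chapter IX, \S6]{Ma}. If $r\neq0$, the group $H^0$ vanishes as well, so an absolute class is determined by its geometric class. If $r=0$, use instead that $\mathrm{Pic}^0(Y)=0$.

Since $\beta_f(0)=0$, only vectors $y=(\delta,y')$ with $\delta\neq0$ occur. The divisor of such a vector meets $\C-\R$ transversally in the fixed points of $\delta$. Therefore
\[
i^*\cl\,Z'_t(\beta_f\otimes\beta')=\sum_{y'\in F^2}\beta'(y')\,\cl\,Z_{t-y_1'^2-y_2'^2}(\beta_f)\quad\text{in }H^2(X_U,\LL^*(1)).
\]
By Proposition \ref{factor}, $\lambda$ factors through a linear form on this group. Hence the product of the formal series $Z(\beta_f)$ with the theta series $\theta(\beta')$ is a modular form, equivariantly in $\beta_f\otimes\beta'$.

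The series $\theta(\beta')$ have no common zero, because the theta series of $NO_F^2$ tends to $1$ as $N\to\infty$. So the quotients of these modular forms by $\theta(\beta')$ glue to a holomorphic modular form. Its expansion is $Z(\beta_f)$, since the ring of formal Fourier series is a domain. Dividing the transformation law by that of $\theta(\beta')$ gives the equivariance in $\beta_f$. All constant terms are zero, so the form is cuspidal.
\end{proof}

\section{A Hilbert--Siegel modular form}

\subsection{The formal Fourier expansion}
\subsubsection{}
Let $T\in\mathrm{Sym}_2(F)$ be totally positive definite. Let $x=(x_1,x_2)\in\BB^2$ have Gram matrix $Q(x)=T$ for the reduced norm. Then
\begin{equation}\label{param}
x_2=x_1(a+\delta),\qquad \nr x_1=T_{11},\quad a=T_{12}/T_{11},\quad\delta\in\BB^0,\quad\nr\delta=\det T/T_{11}^2.
\end{equation}
Put $\mu_x(\xi)=\mu_\delta((x_1^{-1},1)\xi)$.

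The group $\SO(\BB)$ consists of the pairs $(b_1,b_2)$ with $\nr b_1=\nr b_2$, modulo $\A^\times$, acting by $x\mapsto b_1xb_2^{-1}$. It acts on $\Pi$, and $\mu_{bx}(b\xi)=\mu_x(\xi)$. The plane spanned by $x$ is $x_1F(\delta)$. So property iii) of \S\ref{mu} shows that $\mu_{x\gamma}=\mu_x$ for $\gamma\in\GL_2(F)$.

The set $Q(x)=T$ is one orbit under $\SO(\BB)$, with stabilizer $\A_K^\times/\A^\times$. We normalize its measure as in \S\ref{mu}.

\subsubsection{}
Fix $\xi\in\Pi$. Let $\Psi=\Psi_\infty\otimes\Psi_f$ be a Schwartz function on $\BB^2$ with $\Psi_\infty=P\exp(-2\pi\sum_\tau\operatorname{tr}Q(x_\tau))$. Here $P$ is a pluriharmonic polynomial which generates an irreducible $\GL_2(\C)^d$-module $\mathscr P$. Under $\mathrm U(2)^d$, the function $\Psi_\infty$ generates $\mathscr P\otimes\det^2$, the lowest type of a holomorphic module \cite{KV}. For $g\in\Sp_4(\A)$, define
\[
\Theta_T(g)=\int_{Q(x)=T}\omega(g)\Psi(x)\,\mu_x(\xi)\,dx.
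\]
Write $\mathrm m(a)$ and $\mathrm n(b)$ for the usual elements of the Siegel parabolic subgroup, and $\psi$ for the standard additive character. Then
\begin{equation}\label{Psym}
\Theta_T(\mathrm n(b)g)=\psi(\operatorname{tr}Tb)\Theta_T(g),\qquad\Theta_T(\mathrm m(\gamma)g)=\Theta_{{}^t\gamma T\gamma}(g)\quad(\gamma\in\GL_2(F)).
\end{equation}
Let $\SL_2\subset\Sp_4$ be the subgroup acting on the variable $x_2$. Let $\mathcal J$ be the Jacobi group, the product of this subgroup with the Heisenberg unipotent radical that it normalizes.

\begin{lemma}\label{jacobi}
For each $m\gg0$, the series $\Theta_m=\sum_{T_{11}=m}\Theta_T$ converges absolutely and is left invariant under $\SL_2(F)$. It is bounded on each coset $\mathcal J(\A)g$.
\end{lemma}

\begin{proof}
Choose an auxiliary place $v_0$ at which $\xi$ is spherical. Let $\mathsf H$ be the average over $\SL_2(O_{v_0})^2$ followed by $\mathsf R\otimes1-1\otimes\mathsf R$. This operator comes from $\SO(\BB)$, so it commutes with $\Sp_4(\A)$. Replacing $\Psi$ by $\mathsf H\Psi$ multiplies each $\Theta_T$ by $b_1-b_2\neq0$.

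The operator $\mathsf H$ kills every Schwartz function of one variable $x\in M_2(F_{v_0})$. Indeed, on invertible matrices a bi-invariant function depends only on $\det x$ and on the distance in the tree between the base vertex $o$ and $xo$. Summing over the vertices at distance two from $o$, or from $xo$, gives the same result by symmetry. Invertible matrices are dense, so the assertion follows. We can therefore assume that all translates $\omega(g_f)\Psi_f$ vanish at the points $(x_1,ax_1)$ with $a\in\A_f$.

In the coordinates (\ref{param}),
\[
\Theta_m(g)=\int_{\nr x_1=m}\ \sum_{a\in F}\ \sum_{t\gg0}\int_{\nr\delta=t}\omega(g)\Psi\bigl(x_1,x_1(a+\delta)\bigr)\,\mu_\delta\bigl((x_1^{-1},1)\xi\bigr)\,d\delta\,dx_1.
\]
For fixed $g$, the variable $x_1$ stays in a compact set, and $(x_1^{-1},1)\xi$ stays in a finite-dimensional space. The function $\omega(g)\Psi(x_1,x_1(a+\delta))$ is a finite sum of products $f_i(x_1)\alpha_i(a)\beta_i(\delta)$. The group $\mathcal J(\A)$ acts on it through the tensor product of the Weil representations attached to the orthogonal decomposition $\BB=\A\oplus\BB^0$, scaled by $m$. The Heisenberg group acts only on the first factor.

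Take the functions $f_i\alpha_i$ linearly independent. The vanishing at $\delta=0$ then shows that each $\beta_i$ is a sum of functions as in Proposition \ref{GKZ}. So, on $\mathcal J(\A)g$, the series $\Theta_m$ is a finite sum of products of a Jacobi theta function and a cusp form. This proves all the assertions.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{converge}
The series $\Theta=\sum_T\Theta_T$ converges absolutely and defines a holomorphic cusp form on $\Sp_4(F)\backslash\Sp_4(\A)$.
\end{proposition}

\begin{proof}
We follow the method of \cite{Po}. The letter $C$ denotes positive constants depending only on $F$, $\Psi$ and $\xi$. Let $\mathcal K$ be the standard maximal compact subgroup. For $a\in\GL_2(\A)$, put $T[a]={}^taTa$ and
\[
h(T,a)=\sum_\tau\operatorname{tr}T[a]_\tau,\qquad D(T,a)=|\det T[a]_f|^{-1}=|\det a|^{-2}\prod_\tau\det T[a]_\tau.
\]
There is an integer $N$ such that $\Theta_T(\mathrm m(a)\mathcal K)=0$ unless $NT[a]_f$ is integral. We consider only pairs $(T,a)$ with this property.

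Let $b(T,a)$ be the supremum of $|\Theta_T(\mathrm m(a')k)|$ over $k\in\mathcal K$ and over the $a'$ with $a'_f=a_f$ and $T[a']_\infty=1$. The translates of $P$ under $\mathrm U(2)^d$ span $\mathscr P$, which is a polynomial representation. Hence
\begin{equation}\label{decay}
|\Theta_T(\mathrm m(a)k)|\leqslant C\,b(T,a)\,e^{-h(T,a)}.
\end{equation}
Let $b(D)$ be the supremum of $b(T,a)$ over $D(T,a)\leqslant D$. It is finite by (\ref{Psym}), since there are finitely many classes of totally definite integral binary lattices of bounded discriminant.

Consider a pair $(T,a)$ for which $D=D(T,a)$ is large. By Minkowski's theorem and the Iwasawa decomposition, we can assume that $a$ is upper triangular with diagonal $(a_1,a_2)$, that $T[a]_\infty=1$, and that $M=|a_1|^{-2}$ satisfies $C^{-1}\leqslant M\leqslant CD^{1/2}$. Put $m=T_{11}$. Let $s$ be the supremum of $|\Theta_m|$ on $\mathcal J(\A)\,\mathrm m(\mathrm{diag}(a_1,1))\,\mathcal K$. It is finite by Lemma \ref{jacobi}.

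Each $\Theta_{T'}$ with $T'_{11}=m$ is a Fourier coefficient of $\Theta_m$. So $b(T',a')\leqslant s$ whenever $a'$ is upper triangular with first entry $a_1$. By reduction theory for $\SL_2$, the supremum $s$ can be computed on elements $\mathrm n(u)\mathrm m(a')k$, where $a'$ is of this form and $|a_2'|\geqslant C^{-1}$.

Fix such an $a'$ and let $Y\geqslant1$. Count first the entry $T'_{12}$ and then $T'_{22}$. The number of $T'$ with $T'_{11}=m$ and $h(T',a')\leqslant Y$ is at most
\[
C\bigl(1+Y^d|a_1a_2'|^{-1}\bigr)\bigl(1+Y^d|a_2'|^{-2}\bigr)\leqslant CM^{1/2}Y^{2d}.
\]
Each of them has $D(T',a')\leqslant CMY^{2d}$. Take $Y$ to be a sufficiently large constant multiple of $\log D$. By (\ref{decay}), the terms of $\Theta_m$ with $h(T',a')>Y$ contribute at most $s/2$. Therefore
\[
b(T,a)\leqslant s\leqslant CM^{1/2}\,b(CMY^{2d}).
\]
This gives $b(D)\leqslant CD^{1/4}b(D^{2/3})$ for large $D$. By induction, $b(D)=O(D)$.

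Hence $\Theta$ converges absolutely and locally uniformly. By (\ref{Psym}) and Lemma \ref{jacobi}, it is invariant under the rational Siegel parabolic subgroup and under $\SL_2(F)$. These generate $\Sp_4(F)$. It is cuspidal because only positive definite $T$ occur, for every $g$.
\end{proof}

\subsection{Vanishing}

\begin{theorem}\label{vanish}
One has $\lambda_z=0$ for every CM point $z$. In particular, let $e_i\in\Lambda_i^*$ be eigenvectors of $K^\times$ with characters $\nu$ and $\nu^{-1}$. Then
\[
(c,x_\chi(\phi_1),y_{\chi^{-1}}(\phi_2))_K=0
\]
for every $\chi$ of type $\nu$ and all $\phi_i\in\pi_i$.
\end{theorem}

\begin{proof}
Suppose that $\Theta\neq0$ for some $\xi$ and $\Psi$. Let $\mathscr A$ be an irreducible summand of the cuspidal representation generated by $\Theta$. The map $\Psi\mapsto\Theta$ is equivariant. So, for each finite $v$, the component $\mathscr A_v$ is a quotient of the Weil representation attached to the split space $M_2(F_v)$. At each real place, the $\mathrm U(2)$-types of $\mathscr A_\tau$ are polynomial representations tensored with $\det^2$. Their highest weights $(n_1,n_2)$ thus satisfy $n_1\geqslant n_2\geqslant2$.

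At almost all places, Rallis' correspondence of spherical Hecke algebras \cite{Ra} computes the Satake parameter of $\mathscr A$. It is the image of the parameter of $\pi_1\otimes\pi_2$ under $\SO_4(\C)\subset\SO_5(\C)$. Hence the partial standard $L$-function is
\[
L^S(s,\mathscr A)=\zeta_F^S(s)\,L^S(s,\pi_1\times\pi_2).
\]
The second factor does not vanish at $s=1$ \cite{Sh}, so $L^S(s,\mathscr A)$ has a pole there. By the theorem of Kudla and Rallis \cite[Theorem 7.2.5]{KR}, such a pole implies that $\mathscr A$ has a non-zero theta lift to the orthogonal group of a four-dimensional quadratic space $Q'$ over $F$ of trivial discriminant. After changing the sign of $Q'$ if necessary, each $\mathscr A_v$ is a quotient of the Weil representation attached to $Q'_v$. The space $Q'$ is similar to the norm form of a quaternion algebra $B'$ over $F$.

Let $v$ be finite. The dimensions of the first occurrences of $\mathscr A_v$ in the two even Witt towers of trivial discriminant add up to $12$ \cite{SZ}. They cannot both be at most $4$, so $B'_v$ is split. As $d$ is odd, $B'$ must then be split at some real place $\tau$. Thus $Q'_\tau$ has signature $(2,2)$.

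By \cite{Ho}, $\mathscr A_\tau$ contains a $\mathrm U(2)$-type occurring in the joint harmonics for $\mathrm O(2,2)$. For such a type, the positive entries of the highest weight form the partition of a representation of $\mathrm O(2)$ \cite{KV}. The only such partition with two rows is $(1,1)$. So $n_2\leqslant1$, a contradiction.

We have shown that every $\Theta_T$ vanishes, for all $\xi$ and $\Psi$. On the set $Q(x_\infty)=T$, every polynomial agrees with a pluriharmonic one. Hence $\mu_x=0$ for all $x$. Taking $x=(1,\delta)$ gives $\lambda_z=0$.

Finally, over a finite abelian extension of $K$, the classes $x_\chi(\phi_1)$ and $y_{\chi^{-1}}(\phi_2)$ are linear combinations of the classes $x(t\phi_1)$ and $y(t'\phi_2)$, with $t,t'\in\widehat K^\times$. So their triple product with $c$ is a linear combination of the values $\lambda_z(e_1\otimes e_2\otimes t\phi_1\otimes t'\phi_2)$.
\end{proof}

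\section{Selmer groups of Rankin--Selberg convolutions}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem I]
Let $c$ lie in the kernel of the localization map. By \textbf{H2)}, there is an abelian extension $F'/F$ of odd degree greater than one over which $\det\rho=\det\rho'$. It is totally real. By cyclic base change, $\rho$ and $\rho'$ remain modular over $F'$, and \textbf{H1)} still holds. The set $\Sigma$ for $F'$ lies above the set $\Sigma$ for $F$, and restriction to $F'$ is injective on $H^1$. So we can assume that we are in the situation of Sections 2--5. Suppose that $c\neq0$, and represent it by an integral cocycle.

Choose a CM field $K\subset B$ in which all finite discrete series places of $\pi_1$ and $\pi_2$ split. Since all weights have the same parity and the centre acts trivially on $\Lambda$, there are eigenvectors $e_i\in\Lambda_i^*$ of $K^\times$ with inverse characters $\nu$ and $\nu^{-1}$. Apply Theorem \ref{mazur} to $\pi_1$ and to $\pi_2$, with the same $\fl$. We obtain $\chi$ of type $\nu$, with $\chi\neq\chi^\iota$, and vectors $\phi_i$ such that
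\[
x_\chi(\phi_1)\neq0,\qquad y_{\chi^{-1}}(\phi_2)\neq0.
\]
Choose $U$, $L$, $S$ and integral cocycles $x$, $y$ as in Section 3.2. Enlarge $S$ so that the $S$-class groups of $F$ and $K$ are trivial.

Over $\Omega$, the classes $x$ and $x^\iota$ are eigenvectors of $G_K$ with distinct characters, so they are independent. The same holds for $y$ and $y^\iota$. Since $1+\iota$ is non-zero on $W$, Lemma \ref{image} shows that the function
\[
\mathcal D(h)=\bigl\langle c((\iota h)^2),\ \iota\,x((\iota h)^2)\otimes\iota\,y((\iota h)^2)\bigr\rangle
\]
is a non-zero cubic form evaluated on a $\Z_p$-module which spans $W\oplus V_1^2\oplus V_2^2$. Such a module is Zariski dense. So we can fix $h\in H$ with $\mathcal D(h)\neq0$.

Let $n$ be a large power of $p$. Choose $q\notin S$ whose Frobenius equals $\iota h$ in a large finite Galois extension of $F$. We require this extension to contain $L$, $\mu_n$ and the $n$th roots of the $S$-units of $K$, and to trivialize $V_i^\circ$, $\chi$, $c$, $x$ and $y$ modulo $n$. Then $q$ is inert in $K$ and $Nq\equiv-1\pmod n$. Moreover $\Fr_\fq=(\iota h)^2$ is trivial on $L$ and on both lattices $A_i^\circ$ modulo $n$, and every $S$-unit of $K$ is an $n$th power modulo $\fq$.

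Let $\Gamma$ be the quotient of $(O_K/\fq)^\times$ of order $n$. Both the $S$-units and $(O_F/q)^\times$ have trivial image in it. Class field theory therefore gives a character $\kappa\colon G_K\to\Gamma$ as in Section \ref{secder}, trivial on $\A_f^\times$. Lemma \ref{euler}, applied to $(x,\kappa)$ and to $(y,\kappa^{-1})$, provides cocycles $x'$ and $y'$ with
\[
\langle c(\Fr_\fq),\alpha_0\otimes\beta_0\rangle\equiv\mathcal D(h)\pmod n.
\]
By Theorem \ref{vanish}, $(c,\vartheta(x'),\vartheta(y'))_K=0$ for every character $\vartheta$ of $\Gamma$. Proposition \ref{derivative} now gives $p^C\mathcal D(h)\equiv0\pmod n$, with $C$ independent of $n$. This is impossible for large $n$. Hence $c=0$.

For the last assertion, recall that $H^1_f(F_v,W)/H^1_e(F_v,W)$ is the cokernel of $1-\Fr_v$ on $W^{I_v}$ if $v\nmid p$, and the cokernel of $1-\varphi$ on $\mathbf D_\cris(W)$ if $v\mid p$ \cite{BK}. It vanishes exactly when $L_v(W,s)$ has no pole at $s=0$.
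\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
1) Put $V=W^*(1)$. Neither $V$ nor $W$ has global invariants. So the Poitou--Tate formula \cite{FPR} gives
\[
\dim H^1_f(F,V)-\dim H^1_f(F,W)=\sum_{v\mid p}\dim\bigl(\mathbf D_\dR(V|_{G_{F_v}})/\mathrm{Fil}^0\bigr)-\sum_{\tau\mid\infty}\dim H^0(F_\tau,V).
\]
Each real place contributes $2$ to the last sum. The Hodge--Tate weights of $W$ at the embedding $\tau$ are $\pm(k_\tau+k'_\tau-2)/2$ and $\pm(k_\tau-k'_\tau)/2$. So $\tau$ contributes $3$ to the first sum if $k_\tau=k'_\tau$, and $2$ otherwise. Together with Theorem I, this gives the first equality.

The completed $L$-function of $W$ is entire, and it is non-zero at $s=0$ by \cite{Sh} and the functional equation. Its factor at $\tau$ has a simple pole at $s=0$ if $k_\tau=k'_\tau$, and no pole otherwise. This gives the second equality.

2) By Poitou--Tate duality, the cokernel of the localization map on $H^2$ is dual to $H^0(F,W)=0$. Its kernel is dual to the group of classes in $H^1(G_{F,S},W)$ which are locally trivial on $S$. This group vanishes by Theorem I, since $\Sigma\subset S$.
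\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $g^*$ be the complex conjugate of $g$. Then $V_{f,g}^*(1)=\Hom(W_f,W_{g^*})$, and the two determinants differ by $(\varepsilon_f\varepsilon_g)^{\pm1}$. So \textbf{H1--2)} hold. If $\varepsilon_f$ is primitive, each local component of $f$ has the same conductor as its central character, and therefore belongs to the principal series. Thus $\Sigma$ is empty under either hypothesis. Now apply Theorem I and Corollary \ref{cor1}.
\end{proof}

\end{document}
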